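\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Hh}{\mathbb{H}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\A}{\mathcal{A}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\Qa}{\overline{\mathbb{Q}}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fm}{\mathfrak{m}}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}
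\DeclareMathOperator{\fal}{Fal}
\DeclareMathOperator{\spc}{sp}

\title[Zilber--Pink for curves in $\A_g$]{The Zilber--Pink conjecture for curves in $\A_g$ outside five families}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the Zilber--Pink conjecture for every Hodge generic curve in $\A_g$ over $\Qa$, $g\geq 3$, with respect to all special subvarieties outside five explicit families. The curve need not meet the boundary or contain a special point. In particular, all but finitely many abelian varieties on the curve have an endomorphism ring of rank at most $3$, and are Hodge generic if that ring is $\Z$. The main step is a height bound which is polynomial in the degree.
\end{abstract}

\maketitle

\section{Introduction}

For curves, the Zilber--Pink conjecture \cite{Pink} reads as follows.

\begin{conj}\label{ZP}
Let $C$ be an irreducible curve in a Shimura variety, and suppose that $C$ is Hodge generic, that is, contained in no proper special subvariety. Then only finitely many points of $C$ lie on special subvarieties of codimension at least $2$.
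\end{conj}

Let $\A_g$ be the moduli space of principally polarized abelian varieties of dimension $g$. We assume throughout that $g\geq3$. Every proper special subvariety then has codimension at least $2$, so the conjecture says that the abelian variety $A_x$ has Hodge group $\Sp_{2g}$ for all but finitely many $x\in C$.

The CM points of $C$ are finite in number by Tsimerman's proof of the Andr\'e--Oort conjecture for $\A_g$ \cite{Ts}. He bounds their heights by the averaged Colmez formula, and converts this into a lower bound for Galois orbits by the Masser--W\"ustholz theorem. For other points there is no such formula, and the height bound is the main difficulty. Daw and Orr \cite{DO} obtain it for points with extra endomorphisms by Andr\'e's $G$-function method \cite{AG}, provided that the family over $C$ degenerates to a torus. Recently Conjecture \ref{ZP} has been announced without such a hypothesis for curves in $\A_2$ over $\Qa$ by OpenAI \cite{OAI}, and for curves in $Y(1)^3$ by Papas \cite{Pap}.

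Here we treat all $g\geq3$, and Hodge classes of every kind. Call a Hodge group \emph{large} if over $\Qa$ it is conjugate in $\Sp_{2g}$ to $\Sp_{2g}$ itself or to one of the standard subgroups
\begin{equation}\label{list}
\begin{gathered}
\Sp_{2a}\times\Sp_{2g-2a},\qquad \Sp_2\times\Sp_2\times\Sp_{2g-4},\\
\GL_1\times\Sp_{2g-2},\qquad \GL_g,\qquad \SL_g.
\end{gathered}
\end{equation}
Call it \emph{small} otherwise.

\begin{thm}\label{main}
Let $C\subset\A_g$ be a Hodge generic curve defined over $\Qa$. Then only finitely many $x\in C$ have a small Hodge group.
\end{thm}

\begin{cor}\label{maincor}
For all but finitely many $x\in C$ the following hold.
\begin{enumerate}
\item $\End(A_x)$ has rank at most $3$.
\item If $\End(A_x)=\Z$, then the Hodge group of $A_x$ is $\Sp_{2g}$.
\item The Hodge classes on all powers of $A_x$ are generated by divisors, unless $g$ is even and $A_x$ is of Weil type.
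\end{enumerate}
\end{cor}

By (2), Conjecture \ref{ZP} for $C$ is reduced to a statement about endomorphisms. We do not prove the whole conjecture: the five families \eqref{list} are not covered. The arithmetic behind Theorem \ref{main} is the following bound.

\begin{thm}\label{height}
There are constants $c,\kappa$, depending on $C$, such that every $x\in C$ with small Hodge group satisfies
$$h_{\fal}(A_x)\leq c\,[\Q(x):\Q]^{\kappa}.$$
\end{thm}

\subsection{Proof sketch of Theorem \ref{height}}

Fix one point $b\in C$ with small Hodge group, and let $x$ be another point, of degree $d$, with a group of the same type. The height of $x$ is comparable to a sum over the places $v$ at which $x$ is close to $b$. Each of these places gives an isomorphism $Y_v:A_x[\ell]\to A_b[\ell]$. An auxiliary polynomial on the cover of level $\ell$ shows that the $Y_v$ cannot lie on a common hypersurface for places carrying a proportion $1/d$ of the height, unless that height is polynomial in $d$. We prove the same for pairs of points.

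To find a hypersurface we apply a Frobenius element at $v$. It takes $x$ to one of $d$ conjugates $x'$, and it preserves the relative position of the two Hodge groups. This is an equation for the pair $(x,x')$, which suffices unless the pair lies on one of finitely many isogeny correspondences, such as the diagonal. In that case Frobenius becomes an operator normalizing both Hodge groups. We show that two small groups in general position admit no such operator. So $Y_v$ is not in general position, and we again have an equation.

\subsection{Paper outline}

Section 2 collects facts on Hodge groups and heights. Section 3 contains the group theory, and Section 4 the auxiliary polynomials. They are combined in Section 5 to prove Theorem \ref{height}. In Section 6 we bound the size of a Hodge class in terms of the degree. Section 7 carries out the point counting.

\subsection{Acknowledgements}

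Several ideas are borrowed. The use of one unlikely point as a base point for the others comes from Daw, Orr and Papas \cite{DOP}. Sorting the places by Frobenius and pairing a point with its conjugate is the device used in \cite{Pap}, which builds on \cite{OAI}. There it is applied to $G$-functions and traces of isogenies. We replace $G$-functions by finite covers, which lets us handle arbitrary Hodge classes at all places. For a single point, Proposition \ref{runge} is a form of Weil's decomposition theorem in the tradition of Sprind\v{z}uk, Bombieri \cite{Bom} and D\`ebes \cite{Deb}. Section 3 is close in spirit to the study of base sizes in \cite{BGS}, and Section 7 follows the strategy of Pila and Zannier in the form given by Habegger and Pila \cite{HP}.

\section{Background}

We write $F\prec F'$ if $F\leq cF'^{\kappa}$ for positive constants $c,\kappa$ depending only on the data regarded as fixed. We fix an embedding $\Qa\subset\C$. Let $V=\Q^{2g}$ with its standard symplectic form, let $G=\Sp(V)$, and let $\fg$ be its Lie algebra.

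\subsection{Hodge groups}

Let $A$ be a principally polarized abelian variety over $\Qa$, and identify $H_1(A,\Q)$ with $V$. The Hodge group $H(A)\subset G$ is connected and reductive, contains $-1$, and fixes no non-zero vector. Its commutant in $\End(V)$ is $\End(A)\otimes\Q$. Here and below, endomorphisms are taken over $\Qa$. The \emph{type} of $A$ is the $G(\Qa)$-conjugacy class of $H(A)$.

\begin{lem}\label{hodge}
\begin{enumerate}
\item There are finitely many types in each dimension.
\item For $\sigma\in\Gal(\Qa/\Q)$, the map $\sigma:V_\ell A\to V_\ell A^\sigma$ carries $H(A)_{\Q_\ell}$ to $H(A^\sigma)_{\Q_\ell}$.
\item If $A$ is defined over a number field $k$, there is an extension $L/k$ of degree $O_g(1)$ such that $\Gal(\Qa/L)$ acts on every $V_\ell A$ through $\Gm\cdot H(A)$.
\end{enumerate}
\end{lem}

\begin{proof}
There are finitely many conjugacy classes of connected semisimple subgroups of $G_{\Qa}$, so we may fix the derived group of $H(A)$. After conjugating by its centralizer, a maximal torus of $\Gm H(A)$ lies in a fixed torus of $\GL(V)$. It is generated by cocharacters whose weights on $V$ are $0$ and $1$, and these are finite in number. This gives (1).

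Part (2) follows from Deligne's theorem that Hodge classes on abelian varieties are absolute \cite{Del}. By (1), $\Gm H(A)$ is the pointwise stabilizer of the Hodge classes in $\bigoplus_{j\leq n}\End(V)^{\otimes j}$ for some $n=n(g)$. By \cite{Del}, $\Gal(\Qa/k)$ acts on this $\Q$-vector space of classes through a finite group, compatibly with all $\ell$-adic realizations. Finite subgroups of $\GL_r(\Q)$ have order $O_r(1)$, whence (3).
\end{proof}

The monodromy group of a Hodge generic curve is Zariski dense in $G$ by \cite{And}. Hence it surjects onto $G(\F_\ell)$ for all large primes $\ell$, by \cite{MVW}.

\subsection{Heights}

We normalize the places $v$ of $\Qa$ to extend the usual absolute values of $\Q$. We give the set of places above a place $w$ of a number field $k$ the measure $[k_w:\Q_w]/[k:\Q]$. Then the Weil height of $a\in\Qa^\times$ is
$$h(a)=\int\log^+|a|_v\,dv=\int\log^+|a|_v^{-1}\,dv.$$
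The \emph{size} of a polynomial over $\Qa$ is the maximum of $2$, its degree, and the affine logarithmic height of its vector of coefficients. The size of a subvariety is defined likewise from its degree and its height. We use three standard facts, always for polynomials in a bounded number of variables.
\begin{itemize}
\item Resultants, and suitably normalized factors, of polynomials of size at most $B$ have size $\prec B$.
\item The solution space of a homogeneous linear system with at most $B$ unknowns and of height at most $B$ has a basis of height $\prec B$, by Cramer's rule.
\item If an irreducible variety and a polynomial have size at most $B$, then each component of their intersection has size $\prec B$. This is the arithmetic B\'ezout theorem \cite{BoGS}.
\end{itemize}

\subsection{The Masser--W\"ustholz estimates}

\begin{thm}\label{MW}
Let $A$ be a principally polarized abelian variety of dimension $g$ over a number field $k$, and put $M=\max([k:\Q],h_{\fal}(A))$. The following hold with constants depending only on $g$.
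\begin{enumerate}
\item If $B$ is isogenous to $A$ over $k$, there is an isogeny $A\to B$ of degree $\prec M$.
\item $\End(A)$ has a basis whose elements have Rosati norm $\prec M$.
\item A period matrix $\tau$ of $A$ in the Siegel fundamental domain satisfies $\|\operatorname{Im}\tau\|\prec M$.
\end{enumerate}
\end{thm}

For (1) see \cite{MW2} or \cite{GR}. Part (2) is the discriminant estimate of \cite{MW1} combined with Minkowski's second theorem. Part (3) is Masser's matrix lemma, for which see \cite{Aut}.

\section{Hodge groups in general position}

In this section we extend scalars to an algebraically closed field $\Omega\supset\Qa$. Let $H\subset G$ be a small Hodge group, with Lie algebra $\fh$ and normalizer $N$. A \emph{block} of $V$ is the isotypic component of a self-dual irreducible $H$-module, or the sum of the isotypic components of two non-isomorphic dual ones. The blocks are non-degenerate and mutually orthogonal, and $N$ permutes them. Call $s\in G$ \emph{balanced} if it is semisimple and has no eigenspace of dimension greater than $g$. ``General'' means outside a proper closed subset.

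\begin{prop}\label{group}
There is a non-zero sum of blocks $U$ with the following property. Given $n,n'\in N$, for general $\gamma\in G$ every balanced element of $nH\cap\gamma n'H\gamma^{-1}$ acts on $U$ as a scalar.
\end{prop}

The exceptional $\gamma$ form a constructible family over $N\times N$, defined over $\Qa$. So they lie on a hypersurface of $G$ whose degree is bounded independently of $n$, $n'$ and $\Omega$.

Put $H'=\gamma H\gamma^{-1}$, and mark the objects attached to $H'$ with a prime. If $M\supset H$ is a connected subgroup, then $m^{-1}\gamma m'$ is general for general $\gamma\in G$ and $m,m'\in M$. Thus, when studying $N\cap N'$, we may first put $M$ and $M'$ in general position, and then conjugate $H$ and $H'$ by general elements of $M$ and $M'$.

\begin{lem}\label{twoforms}
Let $q,q'$ be non-degenerate quadratic forms on a symplectic space of dimension $2n$. After $q'$ is moved by a general symplectic map, only finitely many symplectic maps preserve both $q$ and $q'$ up to sign.
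\end{lem}

\begin{proof}
Write $q(v)=\langle rv,v\rangle$ with $r\in\mathfrak{sp}_{2n}$ invertible. Choosing one eigenvalue of $r$ from each pair $\pm\lambda$ shows that its centralizer lies in a conjugate of $\GL_n$. So it suffices to find two conjugates of $\GL_n$ with finite intersection. Decompose the space into $n$ orthogonal planes. Choose involutions $r_1,r_2\in\mathfrak{sp}_{2n}$ which preserve the planes and are in general position on each. Then $r_1r_2+r_2r_1$ acts on the planes by distinct scalars, and the common centralizer is $\{\pm1\}^n$.
\end{proof}

Define $\mu(v)\in\fh$ by $\tr(\mu(v)X)=\langle Xv,v\rangle$ for all $X\in\fh$, and put $Q(v)=\tr(\mu(v)^2)$. This quartic form is invariant under $N$.

\begin{lem}\label{quartic}
If $Q$ vanishes on a block, then $H$ acts on that block through its full symplectic group.
\end{lem}

\begin{proof}
Let $\lambda\neq0$ be a highest weight of the block, and let $u,u'$ be vectors of weights $\pm\lambda$ with $\langle u,u'\rangle=1$. Then $\mu(u+u')$ is the sum of the vector dual to $2\lambda$ and of terms in the root spaces of $\pm2\lambda$. If the latter terms vanish, then $Q(u+u')=4(\lambda,\lambda)\neq0$. So $2\lambda$ is a root. This forces $\lambda$ to be the highest weight of the standard representation $W$ of a symplectic factor of $H$. The block is then $W\otimes\Omega^m$, with $\Omega^m$ orthogonal. If $m\geq2$ we may take $u,u'$ to have isotropic second factors, and the root terms vanish again. Hence $m=1$.
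\end{proof}

\subsection{One block}

We prove Proposition \ref{group} with $U=V$. Let $s$ be balanced. Let $2m_\pm$ be the multiplicities of the eigenvalues $\pm1$, and $m_i$ those of the other pairs of inverse eigenvalues. The centralizer of $s$ has dimension
$$m_+(2m_++1)+m_-(2m_-+1)+\sum m_i^2\leq g^2+g=\dim G-g^2.$$
So the triples $(s,s',\gamma)$ with $s\in nH$ balanced, $s'\in n'H$ and $s=\gamma s'\gamma^{-1}$ form a set of dimension at most $2\dim H+\dim G-g^2$. We are therefore done if
\begin{equation}\label{dim}
\dim H<g^2/2.
\end{equation}

Now $V$ is $W^m$ with $W$ irreducible and self-dual, or $(W\oplus W^*)^m$ with $W$ irreducible and not self-dual. Since $H$ acts faithfully on $W$, \eqref{dim} holds if $V=W^m$ with $W$ orthogonal or $m\geq3$, and if $V=(W\oplus W^*)^m$ with $m\geq2$. Two cases remain.

\emph{The module $V$ is irreducible.} The Hodge cocharacter has two weights, so it is non-trivial in exactly one simple factor of $H$. Hence Galois permutes the simple factors transitively, and $V$ is a tensor product of an odd number $k$ of symplectic representations of the same dimension $n_0$.

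Suppose $k=1$. If $\dim H\leq2g$, then either $g\geq5$ or $H=\SL_2$, and \eqref{dim} holds. By the table in \cite{AVE}, the irreducible symplectic representations of simple groups with $\dim H>2g$, other than the standard one of $\Sp_{2g}$, are
$$(C_3,14),\ (A_5,20),\ (B_5,32),\ (D_6,32),\ (E_7,56),\ (B_6,64).$$
All of them satisfy \eqref{dim}.

If $k\geq3$, then $\dim H\leq kn_0(n_0+1)/2$, which gives \eqref{dim} unless $g=4$ and $\fh=\mathfrak{sl}_2^3$. In that case $\dim G=36$. A balanced $s$ with $s^2\neq1$ has a centralizer of dimension at most $16$, so such triples have dimension at most $9+9+16$. As $N^0=H$, the involutions of $N$ form finitely many $H$-classes, each of dimension at most $6$. So the other triples have dimension at most $6+6+20$. Both numbers are less than $36$.

\emph{The module $V$ is $W\oplus W^*$, with $W$ symplectic or not self-dual.} The centralizer of $H$ in $\fg$ is spanned by an involution $r$, whose centralizer $M\cong\GL_g$ contains $H$. An element $s\in N\cap N'$ preserves $r$ and $r'$ up to sign. By Lemma \ref{twoforms} it lies in a finite set depending only on $r$ and $r'$.

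Conjugate $H$ by a general element of $M$. If a member $s$ of this finite set still normalizes $H$, it normalizes every $M$-conjugate of $H$. So the connected normal subgroup $[s,M]$ of $M$ lies in $N$. It cannot contain $\SL_g$, for then $\fh$ would be a non-central ideal of $\mathfrak{gl}_g$, and $H$ would be large. Hence $s$ centralizes $\SL_g$, and as $g\geq3$ we get $s=a+a'r$ with $a,a'\in\Omega$. If $a'\neq0$, the relation $sr'=\pm r's$ forces $rr'=\pm r'r$, which fails in general position. So $s$ is a scalar.

\subsection{Several blocks}

Let $s\in N\cap N'$. Let $e_1,\dots,e_j$ be the projectors onto the blocks, with $j\geq2$, and let $\bar e_a$ be their traceless parts. The element $s$ induces permutations $\pi,\pi'$ of the two sets of blocks, with
$$\tr(\bar e_a\bar e'_c)=\tr(\bar e_{\pi a}\bar e'_{\pi'c}).$$
As $\gamma$ is general, these are identities in $\gamma$. The $\bar e_a$ lie in the irreducible representation of $G$ on traceless self-adjoint operators, so $\bar e_a\otimes\bar e_c=\bar e_{\pi a}\otimes\bar e_{\pi'c}$. Thus $\pi$ and $\pi'$ are trivial, unless $j=2$ and both are transpositions.

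Divide the blocks into two groups, with sums $W_1$ and $W_2$, where $\dim W_1=2k\leq\dim W_2$. The division is specified in each case below, and we take $U=W_1$. Let $e$ be the projector onto $W_1$. In general position, $ee'e$ has $k$ distinct eigenvalues on $W_1$, different from $0$ and $1$. Its eigenspaces are orthogonal non-degenerate planes $P_1,\dots,P_k$. With $V_0=W_2\cap W_2'$, we have orthogonal decompositions
\begin{align*}
W_1&=\bigoplus P_i,& W_2&=V_0\oplus\bigoplus(1-e)e'P_i,\\
W_1'&=\bigoplus e'P_i,& W_2'&=V_0\oplus\bigoplus(1-e')P_i.
\end{align*}
We identify the four copies of $P_i$. If $s$ commutes with $e$ and $e'$, it acts on all four by the same $s_i\in\SL(P_i)$.

Now take $M=\Sp(W_1)\times\Sp(W_2)$. We may assume that in each of the four spaces the planes are in general position with respect to the restricted invariants of $H$ or $H'$. We may also \emph{rotate} these invariants, in any one of the four spaces, by a general element of $\SL(P_i)$ or of $\Sp(V_0)$.

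\emph{Exchanged blocks.} Suppose that $j=2$ and that $\pi,\pi'$ are transpositions. As $H$ is small, Lemma \ref{quartic} shows that $Q$ is non-zero on one block, hence on both. Since $s$ commutes with $(e-e')^2$, it maps $P_1$ to its copy in $W_2$. This map and the corresponding map from $W_1'$ to $W_2'$ determine each other. A non-zero binary quartic has a stabilizer of dimension at most $1$ in $\SL_2$. So compatibility with $Q$ and with $Q'$ confines the map to two subsets of dimension at most $1$ of an $\SL_2$-torsor. After a rotation these are disjoint. We may therefore assume that $s$ preserves every block.

\emph{The form $Q$ is non-zero on some block.} We choose the division with $k\geq2$ if possible, and let $W\in\{W_1,W_2\}$ be such that $Q|_W\neq0$. If this is impossible, then $k=1$, and either $j=2$ or $g=j=3$. We can then take $W=W_2$. Indeed, for $j=3$ we may choose the division accordingly, and for $j=2$ the vanishing of $Q|_{W_2}$ would make $H$ large.

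We claim that every $s_i$ is $\pm1$. If $Q|_W$ is not a square, neither is $Q|_{P_i}$, which therefore has a finite stabilizer in $\SL(P_i)$. The same holds for $Q'$, and after a rotation the two stabilizers meet in $\{\pm1\}$.

Otherwise $Q|_W=q^2$, where $q$ is invariant under $H$, and $s^*q=\pm q$. As $H$ fixes no linear form, $q$ has rank at least $2$, so $q|_{P_i}$ is non-degenerate. Let $r_i,r_i'\in\mathfrak{sl}(P_i)$ correspond to $q$ and $q'$. Then $s_i$ preserves both up to sign. If $s^*q=q$, general position gives $s_i=\pm1$.

Suppose that $s^*q=-q$. Then $s_1$ is proportional to $[r_1,r_1']$, and so takes infinitely many values as $r_1'$ is rotated. Put $B=P_2$ if $k\geq2$, and $B=V_0$ if $k=1$. The form $q|_B$ is non-degenerate. This is clear if $B$ is a plane. If it is not, then $W$ is a single block. In that case $q$ corresponds to a non-zero central element of the centralizer of $\fh$ in $\mathfrak{sp}(W)$. That centralizer is $\mathfrak{gl}_m$, $\mathfrak{so}_m$ or $\mathfrak{sp}_m$, so the element is invertible, and $q$ is non-degenerate on $W$ and on the general subspace $B$.

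By Lemma \ref{twoforms}, $s|_B$ lies in a finite set, which is unaffected by rotating $r_1'$. So one value of $s|_B$ occurs with two different values of $s_1$. Their ratio is a non-trivial element of the torus centralizing $r_1$, and it fixes the pairing $P_1\times B\to\Omega$ given by $q$. This pairing must then vanish. Thus $q(u,v)=0$ for a general pair with $\langle u,v\rangle=0$, hence for all such pairs. Taking $u=v$ gives $q=0$, a contradiction. The claim follows.

If two of the signs $s_i$ were different, then $Q(u+v)=Q(u-v)$ for a general pair in $W$ with $\langle u,v\rangle=0$. Specializing to $u=v$ would give $Q|_W=0$. So $s$ is a scalar on $U$.

\emph{The form $Q$ vanishes on every block.} By Lemma \ref{quartic} and Goursat's lemma, $H$ is the product of the symplectic groups of the blocks. As $H$ is small, either $j\geq4$, or $j=3$ and the middle block in order of dimension has dimension at least $4$. In the first case we put at least two blocks in each of $W_1$ and $W_2$. In the second we let $W_1$ be the middle block, so that $V_0\neq0$. In both cases $k\geq2$.

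Let $W\in\{W_1,W_2\}$ contain at least two blocks, and let $f$ be the projector onto one of them. The form $\omega(u,v)=\langle fu,v\rangle$ is invariant under $s$. It pairs two general orthogonal planes of $W$ perfectly, as one checks in dimension $4$. Comparing $\omega$ and $\omega'$ on $P_1\times P_2$ gives an automorphism of $P_1$ commuting with $s_1$. After rotating $P_2$, this automorphism is general up to scalars.

If $j\geq4$ we obtain two independent such automorphisms, from $W_1$ and from $W_2$, so $s_1=\pm1$. If $j=3$ we obtain one from $W_2$. In addition, $\omega$ and $\omega'$ give equivariant injections $\alpha,\alpha':P_1\to V_0$. Rotating $V_0$ replaces $\alpha'^*\alpha$ by $\alpha'^*u\alpha$ with $u\in\Sp(V_0)$, and these elements span $\End(P_1)$. A general one does not commute with the first automorphism, so again $s_1=\pm1$. Finally, $\omega$ pairs $P_1$ perfectly with each other $P_i$, so $s_i=s_1$. This proves Proposition \ref{group}. \qed

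\section{Proximity and torsion points}

\subsection{Setup}

Replace $C$ by a smooth irreducible finite cover over a number field $K$ which carries a principally polarized abelian scheme, and fix $b\in C(K)$. Choose a function $t\in K(C)$ vanishing at $b$, all of whose zeros on the complete curve are simple and lie in $C$.

It is convenient to regard $C$ as a scheme $S$ over $\Q$. The geometric components of $S$ are the conjugates of $C$. They are all Hodge generic, and $A_{\sigma x}=A_x^\sigma$. After removing finitely many points, $t$ is a finite \'etale map from $S$ to an open set $S_0\subset\mathbb{A}^1_\Q$ containing $0$. Put $h(x)=\max(1,h(t(x)))$. By \cite{Fal} we have $h_{\fal}(A_x)\ll h(x)$.

For a prime $\ell$, let $S_\ell\to S$ be the finite \'etale cover parametrizing bases of $A_x[\ell]$. Put $S_1=S$.

\begin{lem}\label{equation}
There is a function $y$ on $S_\ell$ whose characteristic polynomial $f(t,y)$ over $\Q(t)$ lies in $\Z[t,y]$, has size $\prec\ell$, and is separable at $t=0$.
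\end{lem}

\begin{proof}
Embed $S$ in an affine space, and embed the abelian scheme in $\mathbb{P}^n\times S$ by a symmetric line bundle. By \cite[Theorem A]{Sil}, the torsion points of $A_x$ have height $\ll h(x)$. Choose an integral linear form, with coefficients $\prec\ell$, which vanishes at no $\ell$-torsion point above $t=0$. The resulting affine coordinates of the $2g$ basis points, together with the coordinates of $S$, are rational functions $u_i$ on $S_\ell$. They are regular above $t=0$ and separate the points there.

Let $u$ be an integral combination of the $u_i$ with coefficients $\prec\ell$, and let $\theta\in\Q(t)$ be a coefficient of its characteristic polynomial. Then
$$h(\theta(a))\leq c\ell^\kappa(1+h(a))$$
for every $a\in S_0(\Q)$ above which the $u_i$ are regular. Letting $h(a)\to\infty$ gives $\deg\theta\prec\ell$. Applying this to $u=u_i$, we see that the number of excluded $a$ is $\prec\ell$. Interpolation at $2\deg\theta+1$ small integers now shows that the numerator and denominator of $\theta$ have size $\prec\ell$. Choose $u$ to separate the points above $t=0$, and let $y$ be its product with the denominators of all the $\theta$.
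\end{proof}

Each point $\beta\in S_\ell(\Qa)$ above $t=0$ gives a root $y_\beta(t)\in\Qa[[t]]$ of $f$. There are numbers $B_v\geq1$, depending only on $\ell$ and the place of $\Q$ below $v$, such that
\begin{equation}\label{radii}
\int\log B_v\,dv\prec\ell,
\end{equation}
the disc $|t|_v<B_v^{-1}$ lies in $S_0$, and on this disc the $y_\beta$ converge, take distinct values, and are bounded by $B_v$. At finite places this is Hensel's lemma, which gives the radius $|\operatorname{disc}f(0,y)|_v^2$. At infinity the roots are holomorphic up to the first zero of the discriminant of $f$, and they are bounded because $f$ is monic in $y$.

Say that $v$ is \emph{$\ell$-close} for $x$ if $|t(x)|_v<B_v^{-1}$. The cover $S_\ell$ splits over the disc, and moving along its sheets gives a bijection $\spc_v$ from the fibre above $t(x)$ to the fibre above $0$. It preserves geometric components, and it commutes with $\GL_{2g}(\F_\ell)$ and with the projection to $S$. It also satisfies $\spc_{\sigma v}(\sigma z)=\sigma\spc_v(z)$.

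So if $\spc_v(x)=b$ and $v$ is $\ell$-close, we obtain an isomorphism
$$Y_v:A_x[\ell]\to A_b[\ell]$$
respecting the Weil pairings. Suppose that $v$ lies above a prime $p\neq\ell$ outside a fixed finite set. Then $S_\ell\to S_0$ extends to a finite \'etale cover over $\Z_{(p)}$, on which $y$ is regular. In that case $Y_v$ is the isomorphism given by the common reduction of $A_x$ and $A_b$, and it lifts to the Tate modules.

\subsection{Curves in a product}

Let $C_1,C_2$ be geometric components of $S$. Call an irreducible curve $W\subset C_1\times C_2$ an \emph{isogeny curve} if it dominates both factors and the two abelian varieties over its geometric generic point are isogenous. Since the monodromy is Zariski dense, such an isogeny multiplies the polarization by a positive integer.

\begin{lem}\label{finite}
There are finitely many isogeny curves.
\end{lem}

\begin{proof}
Let $D_i$ be an irreducible component of the preimage in the Siegel space $\Hh_g$ of the closed curve in $\A_g$ defined by $C_i$. Let $\Lambda$ be the stabilizer of $D_1$ in $G(\R)$, and put $\Gamma=\Lambda\cap G(\Z)$. The Lie algebra of $\Lambda$ is proper, and it is normalized by the Zariski dense group $\Gamma$. So $\Lambda$ is discrete. As $\Gamma\backslash D_1$ has finite area, $\Gamma$ has finite index in $\Lambda$.

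An isogeny curve gives a rational similitude $\alpha$ with $\alpha D_1=D_2$. Up to scalars, these $\alpha$ lie in one coset of $\Lambda$, hence in finitely many cosets of $\Gamma$. So all isogeny curves lie in finitely many Hecke correspondences. Each of those meets $C_1\times C_2$ in dimension at most $1$.
\end{proof}

\begin{lem}\label{monodromy}
Let $W\subset C_1\times C_2$ be an irreducible curve which dominates both factors and is not an isogeny curve. Suppose that a non-zero polynomial $R(t_1,t_2)$ of degree $\delta$ vanishes on $W$. Then the number of primes $\ell$ for which the monodromy of the normalization of $W$ does not surject onto $G(\F_\ell)^2$ is $\prec\delta$.
\end{lem}

\begin{proof}
Let $\Gamma\subset G(\Z)^2$ be the monodromy group. We first show that it is generated by pairs of matrices $\gamma$ with $\log\|\gamma\|\prec\delta$. Fix semi-algebraic triangulations of the complete curves $\overline{C}_i$, with the punctures among the vertices. Trivialize the local system on the open star of each simplex other than a puncture. The transition matrices form a fixed finite set.

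By \cite[Theorem 5.43]{BPR}, the curve $R=0$ in $\overline{C}_1\times\overline{C}_2$ has a triangulation with $\prec\delta$ open simplices, each mapping into a product of open simplices. Points with more than one branch are necessarily vertices. The fundamental group of $W$ minus the vertices surjects onto $\Gamma$, and it is generated by loops crossing $\prec\delta$ edges. This gives the generators.

Suppose that $\tr\Ad(\gamma_1)=\tr\Ad(\gamma_2)$ for all $(\gamma_1,\gamma_2)\in\Gamma$. By Goursat's lemma the two rational local systems become isomorphic on a finite cover of $W$. The space of maps between them is one-dimensional, so it has type $(0,0)$ by the theorem of the fixed part. Then $W$ is an isogeny curve, contrary to assumption.

The algebra generated by $\Ad(\Gamma)$ is spanned by words of bounded length in the generators and their inverses. So for some such word, the integer $a=\tr\Ad(\gamma_1)-\tr\Ad(\gamma_2)$ is non-zero, and $\log|a|\prec\delta$.

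The maps $W\to C_i$ have degree $O(\delta)$, and $G(\F_\ell)$ has no proper subgroup of index less than $\ell$. So $\Gamma$ surjects onto each factor of $G(\F_\ell)^2$ once $\ell$ exceeds a fixed multiple of $\delta$. If it does not surject onto the product, its image modulo centres is the graph of an automorphism of $\mathrm{PSp}_{2g}(\F_\ell)$. Such an automorphism is induced by $\GSp_{2g}(\F_\ell)$, so $\ell$ divides $a$.
\end{proof}

\subsection{Auxiliary polynomials}

\begin{prop}\label{runge}
Fix $m\geq1$, and let $r\in\{1,2\}$. For $i\leq r$ let $x_i,b_i\in S(\Qa)$, with $t(b_i)=0$ and $\xi_i=t(x_i)\neq0$. If $r=2$, assume that $x_1$ and $x_2$ are Galois conjugate, and that $(x_1,x_2)$ lies on no isogeny curve. Put $h=h(x_1)$.

Let $\V$ be a measurable set of places at which $\spc_v(x_i)=b_i$ and $|\xi_i|_v=|\xi_1|_v$ for all $i$. Suppose that, for some $0<\epsilon\leq1/2$:
\begin{enumerate}
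\item $\int_\V\log|\xi_1|_v^{-1}\,dv\geq\epsilon h$;
\item for every prime $\ell$, as $v$ runs over the $\ell$-close places in $\V$ not above $\ell$, the tuple of isomorphisms $A_{x_i}[\ell]\to A_{b_i}[\ell]$ takes at most $(m/\ell)|G(\F_\ell)|^r$ values.
\end{enumerate}
Then $h\prec1/\epsilon$.
\end{prop}

\begin{proof}
In this proof, \emph{bounded} means $\prec1/\epsilon$. Of any two primes, one carries at most half of the integral in (1). Let $\ell$ be a bounded prime with this property, large enough for the monodromy of each component of $S$ to surject onto $G(\F_\ell)$.

Choose lifts $z_i\in S_\ell(\Qa)$ of the $x_i$, and put $z=(z_i)$. Let $X_i$ be the geometric component containing $z_i$, with functions $t_i,y_i$. Its degree over the $t_i$-line is $M_i\geq|G(\F_\ell)|$. Let $\V'$ be the set of places in (2), and let $\Sigma=\{\spc_v(z):v\in\V'\}$. By (2),
$$|\Sigma|\leq(m/\ell)|G(\F_\ell)|^r.$$
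By \eqref{radii}, the integral of $\log|\xi_1|_v^{-1}$ over $\V'$ is at least $\epsilon h/2$ minus a bounded quantity.

\emph{The construction.} Let $R\in\Qa[t_1,\dots,t_r]$ be a polynomial of bounded size, possibly zero, which vanishes at $\xi=(\xi_i)$. Let $\mathcal{M}$ be a set of monomials of bounded degree in the $t_i,y_i$. Let $D$ be a bounded integer such that the vector of their values at $z$ has affine height at most $3Dh$. Put $T=\lceil8D/\epsilon\rceil$ and $\fm=(t_1,\dots,t_r)$, and assume that
\begin{equation}\label{count}
|\mathcal{M}|>|\Sigma|\cdot\dim\Qa[[t_1,\dots,t_r]]/(R,\fm^T).
\end{equation}
We claim that either $h$ is bounded, or some non-trivial linear combination $P$ of $\mathcal{M}$, of bounded size, vanishes at $z$.

By \eqref{count} there are $P\neq0$ and polynomials $Q_\beta$ of degree less than $T$ such that
$$F_\beta:=P(t,y_\beta(t))-Q_\beta R\in\fm^T\qquad(\beta\in\Sigma).$$
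This is a linear system with a bounded number of unknowns. Its height is bounded by \eqref{radii} and Cauchy's inequalities. So we may take $P$ and the $Q_\beta$ to have bounded size.

On the polydisc of radius $B_v^{-1}$ we have $|F_\beta|_v\leq E_v$, where $E_v\geq1$ and $\int\log E_v\,dv$ is bounded. For $v\in\V'$ and $\beta=\spc_v(z)$ we have $P(z)=F_\beta(\xi)$. The Schwarz lemma gives
$$|P(z)|_v\leq E_v\,(B_v|\xi_1|_v)^T.$$
If $P(z)\neq0$, it follows that, up to bounded additive terms,
$$4Dh\leq T\epsilon h/2\leq h(P(z))\leq3Dh.$$
So $h$ is bounded, which proves the claim.

Since $y_i$ is a root of $f$, we have $h(y_i(z))\leq c\ell^\kappa h$. Hence the condition on $D$ holds, for each choice of $\mathcal{M}$ below, once $D$ is a large enough bounded integer.

\emph{One point.} Take $\ell>9m/\epsilon$, $R=0$, and the monomials $t_1^ay_1^j$ with $a<D$ and $j<M_1$. Then \eqref{count} holds. The polynomial $P$ is not identically zero on $X_1$, so its zeros there have bounded height.

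\emph{Two points, first step.} Take $\ell>81m/\epsilon^2$, $R=0$, and the monomials $t_1^{a_1}y_1^{j_1}t_2^{a_2}y_2^{j_2}$ with $a_i<D$ and $j_i<M_i$. Then \eqref{count} holds, and $P$ is not identically zero on $X_1\times X_2$. Its norm is a non-zero polynomial $R(t_1,t_2)$ of bounded size, and of degree $\delta$ say, which vanishes at $\xi$.

Let $W$ be a component through $(x_1,x_2)$ of the curve $R=0$ in $S_{\Qa}\times S_{\Qa}$. If $t_i$ is constant on $W$, then $t_i-\xi_i$ divides $R$, and $h$ is bounded. So assume that $W$ dominates both factors. It is not an isogeny curve.

\emph{Two points, second step.} We repeat the construction with this $R$ and a new prime $\ell>9m\delta/\epsilon$. By Lemma \ref{monodromy}, we can choose $\ell$ bounded and such that the preimage $W_\ell$ of $W$ in $X_1\times X_2$ is irreducible. Its degree $M$ over the $t_1$-line is bounded, and is at least $|G(\F_\ell)|^2$.

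Choose $M$ monomials in $y_1,t_2,y_2$, with exponents less than $M$, which form a basis of $\Qa(W_\ell)$ over $\Qa(t_1)$. Let $\mathcal{M}$ consist of their products with $t_1^a$ for $a<D$. The dimension in \eqref{count} is at most $\delta T$, so \eqref{count} holds. The new $P$ is not identically zero on $W_\ell$.

The closure of the image of $W_\ell$ in $\mathbb{A}^4$ is a component of $f(t_1,y_1)=f(t_2,y_2)=R=0$. By the arithmetic B\'ezout theorem it has bounded size, and so do the zeros of $P$ on it. Hence $h$ is bounded.
\end{proof}

Hypothesis (2) will always be checked by means of the following lemma.

\begin{lem}\label{density}
Let $F$ be a polynomial of degree at most $n$ over $\Qa_\ell$ which is not identically zero on $G^r$. Then its zeros in $G(\Z_\ell)^r$ have at most $(m/\ell)|G(\F_\ell)|^r$ reductions modulo $\ell$, where $m$ depends only on $g,r,n$.
\end{lem}

\begin{proof}
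We may assume that $\ell$ is large. Then the functions of degree at most $n$ form a saturated submodule of the coordinate ring of $G^r$ over $\Z_\ell$. So a scalar multiple of $F$ reduces to a non-zero function of degree at most $n$ on the irreducible variety $G^r_{\overline{\F}_\ell}$. Its zero set has bounded degree and dimension $r\dim G-1$. It therefore has $O(\ell^{r\dim G-1})$ points over $\F_\ell$.
\end{proof}

\section{Upper bounds for heights}

\begin{proof}[Proof of Theorem \ref{height}]
A point of $C$ which is not Hodge generic is an isolated point of the intersection of $C$ with a special subvariety, so it is algebraic. By Lemma \ref{hodge}(1) we may consider one small type at a time. Choose $b\in C$ of that type, and adopt the setup of Section 4.

Let $U$ be the subspace which Proposition \ref{group} attaches to $H_b=H(A_b)$. It is the image of an idempotent $e_U\in\End(A_b)\otimes E$, for some number field $E$.

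For each of the finitely many isogeny curves $W$, fix a normal curve $\widetilde W$, finite over $W$, and an isogeny $\psi$ between the two abelian schemes on it. Let $c_W$ be the integer by which $\psi$ multiplies the polarization. Choose a finite set of \emph{bad} primes, containing the divisors of the $c_W$ and the primes which ramify in $E$. We require that, away from the bad primes:
\begin{itemize}
\item $S\to S_0$ extends to a finite \'etale map of smooth models, carrying the polarized abelian scheme and the points above $t=0$;
\item each $\widetilde W$ extends, with its isogeny, to a model which is finite over the product, and whose fibres over pairs of points above $t=0$ are flat.
\end{itemize}

Let $x\in C(\Qa)$ have the same type as $b$, with $t(x)\neq0$, and let $d=[\Q(x):\Q]$. By Lemma \ref{hodge}(3) there is a field $L$ of degree $O(d)$, over which $x$ and $b$ are defined, such that $\Gal(\Qa/L)$ acts through $\Gm H_x$ and $\Gm H_b$.

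Let $\V_0$ be the set of places with $\spc_v(x)=b$. The function equal to $\log|t(x)|_v^{-1}$ on $\V_0$, and to $0$ elsewhere, is a local height for the ample divisor $b$. So if $h(x)$ is large,
$$\int_{\V_0}\log|t(x)|_v^{-1}\,dv\gg h(x).$$
We shall cover $\V_0$ by $O(d)$ sets, each satisfying hypothesis (2) of Proposition \ref{runge} with a fixed $m$. One of them then satisfies (1) with $\epsilon\gg1/d$, and the theorem follows.

Let $p_x$ and $p_b$ be the projectors onto the Lie algebras of $H_x$ and $H_b$ which are orthogonal for the trace form. For a symplectic isomorphism $Y:V_\ell A_x\to V_\ell A_b$, put
$$I(Y)=\tr\big(p_b\Ad(Y)\,p_x\Ad(Y)^{-1}\big).$$
This is a polynomial of degree at most $4$ in the entries of $Y$. It satisfies $I(\sigma Y\sigma^{-1})=I(Y)$ for $\sigma\in\Gal(\Qa/L)$. It is not constant. To see this, identify $H_x$ with $H_b$ over $\C$, and restrict $I$ to a compact form of $G$ containing a compact form of $H_b$. There $I\leq\dim H_b$, with equality only on the normalizer of $H_b$.

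\emph{Archimedean and bad places.} We sort these by the place of $L$ below them, which gives $O(d)$ sets. Each set is a single orbit under $\Gal(\Qa/L)$, and $Y_{\sigma v}=\sigma Y_v\sigma^{-1}$. Lift one $Y_v$ to a symplectic isomorphism $Y$ of Tate modules. Then all the $Y_{\sigma v}$ are reductions of zeros of $I-I(Y)$. Lemma \ref{density} gives (2) with $r=1$.

\emph{The other places.} For an embedding $\iota:L\to\Qa$, let $\V_\iota$ be the set of remaining $v\in\V_0$ for which some arithmetic Frobenius element $\sigma\in\Gal(\Qa/\Q)$ at $v$ restricts to $\iota$. There are $O(d)$ such sets. Fix $\iota$ and an extension $\sigma_0$ of it to $\Qa$, and put $x'=\iota x$ and $b'=\iota b$.

Let $v\in\V_\iota$ lie above $p\neq\ell$. Since $\sigma$ fixes $v$, we have $\spc_v(x')=b'$ and $|t(x')|_v=|t(x)|_v$. Reduction gives isomorphisms $Y_v:T_\ell A_x\to T_\ell A_b$ and $Y_v':T_\ell A_{x'}\to T_\ell A_{b'}$, with
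\begin{equation}\label{frob}
Y_v'=\sigma Y_v\sigma^{-1}.
\end{equation}

Suppose first that $(x,x')$ lies on no isogeny curve. As $\sigma_0^{-1}\sigma$ fixes $L$, \eqref{frob} gives
$$I(\sigma_0^{-1}Y_v'\sigma_0)=I(Y_v).$$
This is a non-trivial equation for the pair $(Y_v,Y_v')$, and it is independent of $v$. Lemma \ref{density} gives (2) with $r=2$.

Suppose now that $(x,x')$ lies on an isogeny curve $W$, and lift it to $w\in\widetilde W(\Qa)$. By our choice of bad primes, $w$ has the same reduction at $v$ as some point $w_0$ above $(b,b')$. Dividing $\V_\iota$ into $O(1)$ sets, we may fix $w_0$. The isogenies $\psi_w$ and $\psi_{w_0}$ have the same reduction, so $Y_v'\psi_w=\psi_{w_0}Y_v$. With \eqref{frob} this gives
\begin{equation}\label{twisted}
\Pi:=\psi_{w_0}^{-1}\sigma=Y_v\,(\psi_w^{-1}\sigma)\,Y_v^{-1}\qquad\text{on }V_\ell A_b.
\end{equation}

The map $\sigma$ reduces to the relative Frobenius isogeny. So $\Pi$ is an element of $\End(\overline{A}_b)\otimes\Q$, where $\overline{A}_b$ is the reduction of $A_b$. It satisfies $\Pi^\dagger\Pi=p/c_W$ for the Rosati involution. Hence it is semisimple, and its characteristic polynomial has rational coefficients. As $p/c_W$ is not a square, the eigenvalues $\pm\sqrt{p/c_W}$ have equal multiplicities, while all other eigenspaces are isotropic. Thus
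$$s=\Pi/\sqrt{p/c_W}\in G(\Qa_\ell)$$
is balanced.

Moreover $s$ is not a scalar on $U$. Otherwise $\Pi e_U=\lambda e_U$ for some $\lambda\in\Qa_\ell$. The algebra $\End(\overline{A}_b)\otimes\Qa_\ell$ acts faithfully on $V_\ell A_b\otimes\Qa_\ell$, so $\lambda\in E$. As $U$ is non-degenerate, $\lambda^2=p/c_W$. Then $p$ ramifies in $E$, which was excluded.

By Lemma \ref{hodge}(2), the similitudes $\psi_{w_0}^{-1}\sigma_0$ and $\psi_w^{-1}\sigma_0$ normalize $H_b$ and $H_x$ respectively. Rescale them to symplectic maps $n$ and $n'$, which do not depend on $v$. Identify $V_\ell A_x$ with $V_\ell A_b$ over $\Qa_\ell$ by a symplectic map taking $H_x$ to $H=H_b$. By \eqref{twisted} and the choice of $L$,
$$s\in nH\cap Y_v\,n'H\,Y_v^{-1}.$$
So $Y_v$ is one of the exceptional elements in Proposition \ref{group}. These lie on a hypersurface of bounded degree, independent of $v$. Lemma \ref{density} gives (2) with $r=1$.
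\end{proof}

Smallness was used only in this last case. The other two apply to any Hodge group different from $G$.

\section{Lower bounds for Galois orbits}

Let $\mathcal{T}=\End(V)\oplus\bigwedge^\bullet\fg$, with its standard lattice and norm. Let $F_g\subset\Hh_g$ be the Siegel fundamental domain. Call $\phi\in\mathcal{T}_\R$ \emph{exceptional at} $\tau\in\Hh_g$ if it has Hodge type $(0,0)$ at $\tau$ and is not invariant under $G$.

\begin{prop}\label{tensor}
Let $A$, $k$ and $M$ be as in Theorem \ref{MW}, and let $\tau\in F_g$ be a period matrix of $A$. If $H(A)\neq G$, there is an integral tensor $\phi$, exceptional at $\tau$, with $\|\phi\|\prec M$.
\end{prop}

\begin{proof}
By Theorem \ref{MW}(3), the standard norm and the Hodge norm at $\tau$ differ by a factor $\prec M$. So it suffices to bound the Hodge norm. If $\End(A)\neq\Z$, we take a non-scalar endomorphism from Theorem \ref{MW}(2).

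Suppose that $\End(A)=\Z$. Let $\fh$ be the Lie algebra of $H(A)$, of dimension $r$. Let $\phi$ be a primitive integral vector in the line $\bigwedge^r\fh$. It is exceptional, because $\fh$ is reductive and is not an ideal of $\fg$. The trace form induces an integral quadratic form $\Delta$ on $\bigwedge^r\fg$. Since $\fh_\R$ is stable under the Cartan involution at $\tau$, the squared Hodge norm of $\phi$ is $|\Delta(\phi)|$. We bound this integer in two steps.

\emph{The Galois algebra has small index.} Let $\mathcal{R}_\ell\subset\End(T_\ell A)$ be the $\Z_\ell$-span of the image of $\Gal(\Qa/k)$. It has finite index $i_\ell$ by Faltings' theorems \cite{Fal}. Identify $\End(T_\ell A)$ with $T_\ell(A^{2g})$.

For any finite set of primes, the Galois-stable lattices $\mathcal{R}_\ell$ define an abelian variety $B$ isogenous to $A^{2g}$ over $k$. By Theorem \ref{MW}(1) there is an isogeny $A^{2g}\to B$ of degree $n\prec M$. It is given by right multiplication by some $u\in M_{2g}(\Q)$. Thus
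$$n\mathcal{R}_\ell\subset\End(T_\ell A)\,u\subset\mathcal{R}_\ell$$
for $\ell$ in our set. The middle term is a left ideal containing $n$, so $i_\ell$ divides $n^{4g^2}$. As the set was arbitrary, $\prod_\ell i_\ell\prec M$.

\emph{The index controls $\Delta(\phi)$.} By Lemma \ref{hodge}(1) we may fix the type of $A$. Diagonalize a maximal torus of $H(A)$, of dimension $\rho$ say. Its Lie algebra becomes a subspace of $\C^{2g}$ defined over $\Q$. Let $\mathcal{U}$ be the union of the images of this subspace under permutations of the coordinates.

Consider the $r$-dimensional subalgebras $\fk\subset\fg_\C$ in which every element has a centralizer of dimension at least $\rho$, and has its vector of eigenvalues in $\mathcal{U}$. They form a closed subset of the Grassmannian, defined over $\Q$ and containing $\fh$. Let $\mathcal{X}$ be the affine $\Q$-variety of tuples $(w,a_1,\dots,a_{4g^2})$, where $w\in\bigwedge^r\fk$ for such a $\fk$, and the $a_i\in\GSp(V)$ preserve the subspace $\C w$. Write $\det(a)$ for the determinant of the $a_i$ as vectors in $\End(V)$.

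We claim that $\Delta(w)\neq0$ at every point of $\mathcal{X}$ where $w\neq0$ and $\det(a)\neq0$. Indeed, the $a_i$ then span $\End(V_\C)$ and normalize $\fk$. They preserve the socle of $V_\C$ as a $\fk$-module, so this module is semisimple. Hence $\fk$ is reductive, and a Cartan subalgebra $\mathfrak{t}$ of it is diagonalizable. As $\mathfrak{t}$ has dimension at least $\rho$ and lies in $\mathcal{U}$, it is a rational subspace of $\C^{2g}$. So the trace form is non-degenerate on $\mathfrak{t}$. The radical of the trace form on $\fk$ is a solvable ideal by Cartan's criterion. It is therefore central, so it lies in $\mathfrak{t}$, and so it is zero.

By the Nullstellensatz, there are positive integers $c,\nu$ such that, for every coordinate $w_j$,
$$c\,(w_j\det(a))^\nu=\Delta(w)F_j\qquad\text{on }\mathcal{X}.$$
Here $F_j$ is an integral polynomial in $w$, the $a_i$ and their inverses. Take $w=\phi$, and let the $a_i$ be elements of the Galois image which form a $\Z_\ell$-basis of $\mathcal{R}_\ell$. They normalize $\fh$ by Lemma \ref{hodge}(2). Some coordinate of $\phi$ is an $\ell$-adic unit, so $\Delta(\phi)$ divides $c\,i_\ell^\nu$ in $\Z_\ell$. This holds for all $\ell$, and hence $|\Delta(\phi)|\prec M$.
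\end{proof}

Combining this with Theorem \ref{height}, we find that Galois orbits are large compared with the tensors.

\begin{thm}\label{galois}
Let $x\in C$ have small Hodge group, and let $\tau\in F_g$ be a period matrix of any Galois conjugate of $A_x$. Then there is an integral tensor $\phi$, exceptional at $\tau$, with
$$\|\phi\|\prec|\Gal(\Qa/\Q)\cdot x|.$$
\end{thm}

\section{The Zilber--Pink conjecture}

We now prove Theorem \ref{main}.

\subsection{Setup}

Return to the curve $C\subset\A_g$, defined over a number field $K$. Let $\pi:\Hh_g\to\A_g$ be the uniformization. Its restriction to $F_g$ is definable in the o-minimal structure $\R_{\mathrm{an},\exp}$ by \cite{PS}. Hence so is
$$Z=\{(\phi,\tau)\in\mathcal{T}_\R\times F_g:\ \pi(\tau)\in C,\ \phi\text{ is exceptional at }\tau\}.$$

Let $\check\Hh_g$ be the compact dual. For $\phi\in\mathcal{T}_\C$, the condition that $\phi$ lie in the step $F^0$ of the Hodge filtration defines an algebraic subset $L_\phi\subset\check\Hh_g$.

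\begin{lem}\label{codim}
If $\phi$ is exceptional at $\tau$, then $L_\phi$ has codimension at least $2$ at $\tau$.
\end{lem}

\begin{proof}
The tangent space of $L_\phi$ is contained in $\mathfrak{p}=\{X\in\fg^{-1,1}:X\phi=0\}$. Identify $\fg^{-1,1}$ with the symmetric $g\times g$ matrices. The stabilizer of $\phi$ is a real Lie algebra, so $\mathfrak{p}$ is closed under the triple product $X_1\overline{X}_2X_3+X_3\overline{X}_2X_1$.

Suppose that $\mathfrak{p}$ contains a hyperplane. A unitary change of basis makes the normal vector diagonal, so we may assume that $\mathfrak{p}$ contains all $E_{ij}+E_{ji}$ with $i\neq j$. The triple product of $E_{23}+E_{32}$, $E_{12}+E_{21}$ and $E_{13}+E_{31}$ is $2E_{33}$. By symmetry $\mathfrak{p}=\fg^{-1,1}$. This space and its conjugate generate $\fg_\C$, so $\phi$ is invariant under $G$, a contradiction.
\end{proof}

\subsection{Getting many points of small height}

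Suppose that $C$ has infinitely many points $x$ with small Hodge group. By Theorem \ref{height} and the Northcott property of the Faltings height \cite{Fal}, their degrees $d$ are unbounded. The conjugates of $x$ over $K$ lie on $C$. By Theorem \ref{galois} they give $\gg d$ points $(\phi,\tau)\in Z$, with distinct $\tau$, and with $\phi$ integral of norm $\prec d$.

\subsection{Getting a semi-algebraic path}

We use the following form of the Pila--Wilkie theorem, due to Habegger and Pila \cite[Corollary 7.2]{HP}.

\begin{thm}
Let $Z\subset\R^m\times\R^n$ be definable in $\R_{\mathrm{an},\exp}$, and let $\eta>0$. There is a constant $c$ with the following property. Suppose that the points of $Z$ whose first component is rational of height at most $X$ have more than $cX^\eta$ different second components. Then there is a continuous definable path in $Z$ whose first component is semi-algebraic and whose second component is not constant.
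\end{thm}

Taking $\eta$ small and $d$ large, we obtain such a path $(\phi(u),\tau(u))$ in our set $Z$. After passing to a subinterval, we may assume that it is real analytic, and that $\tau(u)$ is non-constant and lies in one irreducible component $D$ of $\pi^{-1}(C)$.

\subsection{Conclusion}

The Zariski closure of the path in $\mathcal{T}_\C\times\check\Hh_g$ is irreducible. Its image in $\mathcal{T}_\C$ has dimension at most $1$, and its fibre over $\phi$ lies in $L_\phi$. By Lemma \ref{codim}, its dimension is less than $\dim\Hh_g$.

So the path $\tau(u)$, and with it the analytic curve $D$, lies in a proper subvariety of $\check\Hh_g$. But the Zariski closure of $D$ is stable under the monodromy group, which is Zariski dense in $G$. This contradiction proves Theorem \ref{main}. \qed

\begin{proof}[Proof of Corollary \ref{maincor}]
The groups in \eqref{list} have commutants of dimension $2$ or $3$, which gives (1) and (2). By the first fundamental theorem of invariant theory, the tensor invariants of each large group other than $\SL_g$ are generated in degree $2$. Hodge classes of degree $2$ are divisor classes, by Lefschetz. If the Hodge group is a form of $\SL_g$, then $\End(A_x)\otimes\Q$ is an imaginary quadratic field acting with signature $(g/2,g/2)$. This gives (3).
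\end{proof}

\end{document}
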